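\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\cg}{\check g}
\newcommand{\tg}{\tilde g}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\Div}{Div}
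\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Localizing solutions of the Einstein equations in spacetime]{Localizing solutions of the Einstein equations in spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any two vacuum metrics close enough to the Minkowski metric can be \textsl{glued across a timelike slab}. The resulting smooth vacuum metric coincides exactly with the first on one side of the slab and with the second on the other, for a time which is an arbitrarily large multiple of the thickness of the slab. No symmetry, analyticity or matching condition is needed, and the statement is false for the linearized equations. As an application we construct $N$-body spacetimes in which each body, for instance a Kerr black hole, keeps exactly the field that it would have in isolation for any prescribed number of light-crossing times of the system.
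\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Initial data for the vacuum Einstein equations
\[
\G(g):=Ric_g-\tfrac12R_g\,g=0
\]
are very flexible objects. The constraints are underdetermined, and since the work of Corvino \cite{Cor00}, Corvino--Schoen \cite{CS06} and Chru\'sciel--Delay \cite{CD03} it has been known that unrelated solutions can be joined without being altered away from the junction. Carlotto and Schoen \cite{CS16} proved that asymptotically flat data can even be glued to the trivial data across a conical region. They deduced that gravity can be \textsl{shielded}: there are $N$-body data in which no body feels the others. Later work has produced optimal decay rates and thinner supports \cite{ACR21, MT22, LF26}, a gluing theory on null hypersurfaces \cite{ACR21}, and gluing theorems in which the ten linear obstructions are removed \cite{CR22, MOT23}.

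All these results concern a single hypersurface, and they control the spacetime only through the domain of dependence. The flat region of Carlotto and Schoen is known to survive until light can reach it from the gluing region, and no longer. To keep two bodies from interacting for a time $T$ one has to put them at a distance comparable to $T$. Whether gravity can be screened between systems that \textsl{are} in causal contact is a question about the evolution equations.

\begin{problem}
Can two given vacuum spacetimes be glued across a timelike region, without changing either of them outside that region?
\end{problem}

For instance, can a laboratory next to an exact Schwarzschild black hole stay exactly flat while light travels many times between the two?

There are good reasons to expect a negative answer. Modulo diffeomorphisms the Einstein equations are determined, and their Cauchy problem on a timelike hypersurface is ill-posed. Here we are prescribing Cauchy data on \textsl{two} such hypersurfaces. For the linearized equations the gluing is ruled out by Holmgren's theorem (Proposition \ref{pro:holmgren}). For the full equations, unique continuation holds across strongly pseudoconvex hypersurfaces \cite{Ale09, IK13}. The non-uniqueness examples of Alinhac--Baouendi \cite{AB95} and M\'etivier \cite{Met93} concern equations designed for the purpose; see \cite{LL26} for a recent account. The closest spacetime construction that we know of is that of Hintz \cite{Hin24}, who glues a small black hole along a timelike geodesic and preserves the two metrics approximately.

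In this article we show that the answer is affirmative whenever the two fields are weak in the gluing region (Theorem \ref{thm:main}). The two metrics are arbitrary smooth solutions, and no relation between them is required. Two consequences should be mentioned at once.

First: every metric is weak at small scales. Thus small pieces of \textsl{any} two vacuum spacetimes can be placed side by side in a third one, for a time as long as we please compared to their distance (Corollary \ref{cor:germs}).

Second: since the metrics are untouched outside the slab, they may contain black holes or matter there. We obtain $N$-body spacetimes, with bodies at distances of order $d$, in which each body has exactly its own field for a time $Td$, with $T$ arbitrary (Theorem \ref{thm:Nbody}). One of the bodies may be empty Minkowski space, which answers the question about the laboratory.

The screen that separates the two metrics is made of gravitational waves. Two high-frequency beams run along each face of the slab. A third, weaker beam interacts with them and produces a prescribed low-frequency source, which cancels the field that would leak out. One such device leaves a small error, so we use infinitely many, accumulating at the faces. Several ideas are borrowed. High-frequency vacuum metrics go back to \cite{Isa68, CB69}; see \cite{HL24, Tou24} for the modern theory. Interacting waves were studied as sources of new waves in \cite{RR82, KLU18}, and triple interactions of gravitational waves in \cite{LV21}. The nonlinearity was used to remove finitely many obstructions to gluing in \cite{CR22, MOT23}. Linearizing at an auxiliary solution is Coron's return method \cite{Cn92}, and control through mode interactions is due to Agrachev and Sarychev \cite{AS05}. The iteration with smoothing follows Nash \cite{Nas56}.

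\

The article is organized as follows. The gluing theorem is stated in Section \ref{sec:gluthm}. Section \ref{sec:prelim} contains the function spaces and an outline of the proof. In Section \ref{sec:lin} we solve the linearized equations in the presence of a screen, and in Section \ref{sec:nonlin} we construct the screens and solve the nonlinear problem. The $N$-body spacetimes are built in Section \ref{sec:Nbody}.

\section{The gluing theorem}\label{sec:gluthm}

\subsection{Timelike slabs}

We use coordinates $\bx=(t,x,y,z)$ on $\R^4$ and set $u=(y-t)/\sqrt2$, $v=(y+t)/\sqrt2$. The Minkowski metric is $\eta=2\,du\,dv+dx^2+dz^2$. A \textsl{vacuum metric} is a Lorentzian metric with $\G(g)=0$ which is $\mathcal C^\infty$ up to the boundary of its domain. Let
\[
Q_T=\{|x|\le2,\ \ |t|,|y|,|z|\le T\}.
\]
In the linearized theory, the field on one side of a slab determines the field on the other.

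\begin{proposition}\label{pro:holmgren}
Let $T\ge10$ and let $h$ solve the vacuum equations, linearized at $\eta$, in $Q_T$. If the linearized curvature of $h$ vanishes for $x\le-1$, then it vanishes on the whole segment $\{t=y=z=0\}$.
\end{proposition}

\begin{proof}
The components of the linearized curvature solve the flat wave equation, and they vanish near the timelike segment $\{|t|\le 5,\ x=-3/2,\ y=z=0\}$. Every null hyperplane through a point $(0,x,0,0)$ with $|x|<2$ meets that segment. The claim follows from Holmgren's theorem for convex sets \cite[Theorem 8.6.8]{Hor83}.
\end{proof}

\subsection{Statement of the gluing theorem}

\begin{theorem}\label{thm:main}
For every $T\ge1$, $l\in\mathbb N$ and $\varepsilon>0$ there are $m\in\mathbb N$ and $\varepsilon_0>0$ with the following property. Let $g_-$ and $g_+$ be vacuum metrics on $Q_{20T}$ with $\|g_\pm-\eta\|_{\mathcal C^m}<\varepsilon_0$. Then there is a vacuum metric $\hat g$ on $Q_T$ such that $\|\hat g-\eta\|_{\mathcal C^l}<\varepsilon$ and
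\[
\hat g=\begin{cases} g_- & \textrm{for } x\le-1,\\ g_+ & \textrm{for } x\ge1.\end{cases}
\]
\end{theorem}

\begin{corollary}\label{cor:germs}
Let $g_\pm$ be any two vacuum metrics, each written in normal coordinates about some point, and let $T\ge1$. For all small $r>0$ there is a vacuum metric on $rQ_T$ which equals $g_-$ for $x\le-r$ and $g_+$ for $x\ge r$.
\end{corollary}

\begin{proof}
The metrics with components $g_\pm(r\bx)$ are vacuum and converge smoothly to $\eta$ as $r\to0$. Apply Theorem \ref{thm:main} and scale back.
\end{proof}

\begin{remark}
The waves that form the screen are small, but they are much larger than $g_\pm-\eta$. This is why the theorem is compatible with Proposition \ref{pro:holmgren}. It is compatible with \cite{Ale09, IK13} because the region in which we change the metric is bounded by hypersurfaces ruled by null geodesics, and these are not strongly pseudoconvex. The threshold $\varepsilon_0$ depends on $T$, and we make no claim about $T=\infty$.
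\end{remark}

\subsection{Adapted coordinates}

We call a metric \textsl{adapted} if
\begin{equation}\label{eq:adapted}
g^{uu}=g^{ux}=g^{uz}=0,\qquad g^{uv}=g^{xx}=:\Omega .
\end{equation}
The integral curves of $\partial_v$ are then null geodesics, which we call \textsl{rays}. We work in the lens
\[
\D=\{0\le t\le\tfrac14,\ \ |x|,|y|,|z|\le1-2t\}.
\]
Its faces are spacelike for metrics close to $\eta$. Every ray in $\D$ starts on $\{t=0\}$, and $\D\cap\{|x|\le\frac12\}$ is the product of an $x$-interval and a convex set. Fix a finite union $O\subset(-\frac12,\frac12)$ of open intervals with disjoint closures, and a compact set $E\subset O$.

\begin{theorem}\label{thm:corr}
Let $\cg_i$ be adapted metrics which converge to $\eta$ in $\mathcal C^\infty(\D)$ and are vacuum where $x\notin E$. Given $l$ and $\varepsilon$, for all large $i$ there is a vacuum metric $\hat g_i$ on $\D$ with $\|\hat g_i-\eta\|_{\mathcal C^l}<\varepsilon$ which equals $\cg_i$ where $x\notin O$.
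\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} from Theorem \ref{thm:corr}]
It suffices to treat the terms of large index in any sequence of pairs $g_\pm$ converging to $\eta$ in $\mathcal C^\infty$. Using fixed cutoff functions, let $\cg$ equal $g_\pm$ for $\frac12\le\pm x\le\frac32$ and $\eta$ for $|x|\ge\frac74$. Put $O=\{|x|<\frac34\}\cup\{\frac54<|x|<2\}$. After a dilation by $1/(10T)$ and a time translation by $1/8$, the set $Q_T$ lies in the interior of $\D$ and $\cg$ is defined near $\D$.

Define new coordinates, equal to the old ones on $\{t=0\}$, by solving
\[
|du'|_{\cg}^2=0,\qquad \langle du',dx'\rangle_{\cg}=\langle du',dz'\rangle_{\cg}=0,\qquad\langle du',dv'\rangle_{\cg}=|dx'|^2_{\cg},
\]
with $u'$ close to $u$. By the method of characteristics they exist, and they converge smoothly to $(u,v,x,z)$ along the sequence. In these coordinates $\cg$ is adapted, and it is vac' outside a fixed compact set of values of $x'$ in $O$. Apply Theorem \ref{thm:corr} and return to the original coordinates. The resulting vacuum metric equals $g_\pm$ near $\{x=\pm1\}$. Keep it for $|x|\le1$ and use $g_\pm$ elsewhere.
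\end{proof}

From now on $\B=\{\cg_i\}\cup\{\eta\}$. This set is bounded in $\mathcal C^\infty(\D)$. By discarding finitely many terms we may assume that it lies in any given neighborhood of $\eta$.

\section{Some preliminaries}\label{sec:prelim}

\subsection{Two-scale functional spaces}\label{subs:spaces}

Let $\rho(x)=\operatorname{dist}(x,\R\setminus O)$. All metrics in $\B$ are vacuum on $\{\rho\le c\}$, for a fixed small $c>0$. Given a large parameter $\mu$ we put
\[
\delta=\mu^{-2},\qquad \hbar=\mu^{-H},\qquad I=\{2\delta\le\rho\le5\delta\},\qquad J=\{3\delta\le\rho\le4\delta\}.
\]
Thus $I$ and $J$ consist of thin layers, one near each face of the slabs $\{x\in O\}$. Near the faces we always treat these layers one at a time.

We use two kinds of exponents, whose values may change from line to line. The symbol $C_0$ denotes absolute constants which do not depend on $H$. We fix $H$ so that $H\ge C_0+1$ for each of the finitely many $C_0$ that occur. The symbol $C$ denotes absolute constants which may depend on $H$.

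Let $\T^3=(\R/2\pi\mathbb Z)^3$, with coordinates $\theta=(\theta_1,\theta_2,\theta_3)$. For $s\in\R$ and $0<\kappa<2$, let $\F^s_\kappa$ be the space of families, indexed by $\mu$, of smooth functions on $(\D\cap\{\rho\ge\delta\})\times\T^3$ such that
\begin{equation}\label{eq:class}
|\partial_x^j\,\partial_{u,v,z}^\alpha\,\partial_{\theta_1,\theta_2}^\beta\,\partial_{\theta_3}^{j'}f|\lesssim\mu^{s+\kappa|\alpha|+2|\beta|}(\mu^\kappa+\rho^{-1})^j
\end{equation}
for all $j,\alpha,\beta,j'$. We use the same notation for tensors and for smaller ranges of $x$, and we also write $f=O(\mu^s)$. Families may depend on further data: a metric in $\B$, a Fourier index, or the tensor $b$ of Definition \ref{def:approx}. Implicit constants are uniform in these data and in $\mu$, and may depend on everything else. A family is \textsl{negligible}, written $f\equiv0$, if it belongs to $\F^{-\infty}=\bigcap_s\F_\kappa^s$. The mean over $\T^3$ is denoted by $\langle f\rangle$.

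The following facts will be used freely.

\begin{itemize}
\item Orders add under multiplication, and each partial derivative raises the order by at most $2$. Cutoff functions of $\rho/\ell$ have order $0$, whatever the small scale $\ell$.
\item If $f\in\F^{s_0}_\kappa$ for some $s_0$ and $|f|\lesssim\mu^s$, then $f\in\F_\kappa^{s+1}$. This is the usual interpolation inequality, on boxes with the side lengths indicated by \eqref{eq:class}.
\item If $f_j\in\F_\kappa^{s_j}$ and $s_j\downarrow-\infty$, there is an asymptotic sum $f$ with $f-\sum_{i<j}f_i\in\F_\kappa^{s_j}$ for all $j$. It suffices to truncate the series at an index that grows slowly with $\mu$. Hence, if a linear operator $\mathcal E$ lowers orders by a fixed amount, then $1+\mathcal E$ is invertible modulo negligible families.
\item The Fourier coefficients of $f\in\F^s_\kappa$ gain any power of $(1+|(m_1,m_2)|/\mu^2+|m_3|)^{-1}$. Summing a Fourier series with such coefficients costs a factor $\mu^4$.
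\item Stein's extension operator \cite[Chapter VI]{Ste70} for a convex set is bounded in every $\mathcal C^j$. Applied at fixed $x$, it extends functions beyond $\D$ while preserving \eqref{eq:class} and the support in $x$.
\end{itemize}

We usually omit $\kappa$, with the following convention. In an existence statement, the data lie in spaces $\F_\kappa$ and the solution lies in spaces $\F_{\kappa'}$, where $\kappa'>\kappa$ can be prescribed arbitrarily. When a statement is applied repeatedly we choose increments $\kappa'-\kappa$ with an arbitrarily small sum.

\subsection{Phases and Einstein operators}

Introduce the fast coordinates
\[
\bX=(U,V,X,Z)=(\hbar^{-2}u,\ v,\ \hbar^{-1}x,\ \hbar^{-1}z).
\]
We write covectors as $\zeta=(p,\xi,q_X,q_Z)$, so that their flat norm is $2p\xi+|q|^2$. We shall use the five null covectors
\[
\begin{gathered}
\zeta_0=(2,-4,-4,0),\qquad\zeta_1=(-1,\tfrac12,1,0),\qquad\zeta_2=(-1,\tfrac92,3,0),\\
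\zeta_3=(-1,1,1,1),\qquad\zeta_4=(-1,1,1,-1).
\end{gathered}
\]
The last four are linearly independent. The first three, and their flat inner products $s_{ij}$, satisfy
\begin{equation}\label{eq:res}
\zeta_0+\zeta_1+\zeta_2=dV,\qquad s_{12}=-2,\qquad s_{01}=s_{02}=1.
\end{equation}
A function $f(\bx,\theta)$ will eventually be evaluated at $\theta(\bx)=(\zeta_1\cdot\bX,\ \zeta_2\cdot\bX,\ Z)$. The phases $\zeta_j\cdot\bX$ are therefore represented by
\[
\varphi_0=v-\theta_1-\theta_2,\qquad\varphi_1=\theta_1,\qquad\varphi_2=\theta_2,\qquad\varphi_{3,4}=\theta_1\pm\theta_3+v/2.
\]
Geometric operators act on functions of $(\bx,\theta)$ through the total derivatives
\[
\begin{aligned}
D_u&=\partial_u-\hbar^{-2}(\partial_{\theta_1}+\partial_{\theta_2}), & D_v&=\partial_v+\tfrac12(\partial_{\theta_1}+9\partial_{\theta_2}),\\
D_x&=\partial_x+\hbar^{-1}(\partial_{\theta_1}+3\partial_{\theta_2}), & D_z&=\partial_z+\hbar^{-1}\partial_{\theta_3}.
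\end{aligned}
\]
These raise orders by at most $C$. The usual identities remain true, because they hold on every graph $\theta=\theta(\bx)+\mathrm{const}$.

Let $L_g$ be the linearization of $\G$ at $g$. With $\bar h=h-\frac12(\Tr_gh)g$ and $w=\Div_g\bar h$ one has
\begin{equation}\label{eq:L}
2L_gh=-P_g\bar h+\mathscr L_wg-(\Div_gw)g,
\end{equation}
where $P_g$ is the sum of the covariant wave operator $\Box_g$ and curvature terms of order zero. If $g$ is vacuum, then
\begin{equation}\label{eq:bianchi}
\Div_gL_g=0,\qquad\Div_gP_g=\Box_g\Div_g .
\end{equation}

\subsection{The Penrose limit}\label{subs:penrose}

Let $g\in\B$, and restrict to $\{\rho\le c\}$. The \textsl{boosted components} of a tensor are its components in the coframe $\hbar\,d\bX=(\hbar^{-1}du,\hbar\,dv,dx,dz)$. We label them by $U,V,X,Z$, and the indices $A,B$ range over $X,Z$. When using them we absorb a factor $\hbar^2$ into $\G,L,P,\Box$ and a factor $\hbar$ into $\Div$. This amounts to computing with the metric $\hbar^{-2}g$ in the coordinates $\bX$. Passing between ordinary and boosted components shifts orders by at most $C$.

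By \eqref{eq:adapted}, the boosted components of $g$ and $g^{-1}$ are polynomials in $\hbar$. So are the derivatives $\hbar^2D_u$, $D_v$, $\hbar D_x$, $\hbar D_z$. Setting $\hbar=0$ yields \textsl{model operators} $L^0,P^0,\Box^0,\Div^0$, which differ from the true ones by operators of order $C_0-H$. They act on each ray separately. In fact they are the operators of the Penrose limit \cite{Pen76} along the ray, namely of the vacuum plane wave
\[
2\Omega^{-1}(V)\,dU\,dV+\gamma_{AB}(V)\,dX^AdX^B,\qquad\gamma^{XX}=\Omega.
\]

Give the weights $2,1,1,0$ to the lower indices $U,X,Z,V$ and to the corresponding derivatives. The homothety $(U,V,X^A)\mapsto(\lambda^2U,V,\lambda X^A)$ shows that a component of weight $j$ of $L^0h$, $P^0h$ or $\Div^0h$ contains only terms of total weight $j+2$. Since $\partial_U$ is parallel, we get
\begin{equation}\label{eq:P0}
P^0=2\Omega\,\partial_U\partial_V+\gamma^{AB}\partial_A\partial_B+M_0\partial_U+M_1^A\partial_A+M_2 .
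\end{equation}
Here $M_i$ is a matrix which sends components of weight $j+i$ to components of weight $j$, and which vanishes when $g=\eta$. The operator $\Box^0$ on one-forms has the same structure.

For tensors independent of $\theta$, the weights give two further facts.
\begin{enumerate}[(M1)]
\item $(\Div^0F)_\nu$ is the sum of $\Omega\,\partial_vF_{U\nu}$ and of terms of order zero in the components $F_{U\nu'}$ and $F_{AB}$.
\item A tensor with only $UA$-components is sent by $L^0$ to one with only $VA$-components, with leading term $\frac12\Omega\,\partial_v^2h_{UA}$. The tensor $f\gamma_{AB}$ is sent to one with only a $VV$-component, with leading term $-\partial_v^2f$. Hence the components $VA$ and $VV$ of a source can be removed by solving ordinary differential equations along the rays.
\end{enumerate}

\subsection{Outline of the proof}

We have to solve $Lh=F$ with $h$ supported in the slabs. If $\langle F\rangle=0$, the solution travels along the rays and stays in the slabs (Subsection \ref{subs:osc}). A source independent of $\theta$ radiates through the faces. We let it radiate and cut the radiation off, which leaves a source in $J$ (Subsection \ref{subs:mean}). By (M1) and (M2), it remains to cancel the components $F_{AB}$ of this source and the initial values of $F_{U\nu}$. For this we add to the background a \textsl{screen}, which consists of waves with phases $\varphi_1,\dots,\varphi_4$. The resonance \eqref{eq:res} produces the components $AB$, and the self-interaction of the four waves produces the initial values (Subsections \ref{subs:three} and \ref{subs:screen}).

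Newton's method then reduces the error to $O(\mu^{-\infty})$. We repeat the process with $\mu$ replaced by a power of $\mu$, using a new screen closer to the faces. A screen has a gravitational field of its own, which is too large for that screen to cancel. Each screen is therefore inserted one step in advance, and its field is cancelled by the previous one. The first screen is built from three-dimensional gravity, where matter has no field outside its support.

\section{Solving the linear problem}\label{sec:lin}

In this section $g\in\B$, and the order $r$ may be $-\infty$.

\subsection{Oscillating sources}\label{subs:osc}

Boosted components are used throughout this subsection.

\begin{lem}\label{lem:osc}
Let $F\in\F^s$ be supported in $I$, with $\langle F\rangle=0$ and $\Div_gF\in\F^r$. There is $h\in\F^{s+C_0}$ such that $L_gh-F\in\F^{r+C_0}$. Moreover, $h$ contains only Fourier modes that occur in $F$, and it vanishes on every $x$-interval on which $F$ does.
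\end{lem}

\begin{proof}
We first prove the statement for $L^0$ and $\Div^0$, one mode $e^{im\cdot\theta}$ at a time. Modes with $|m_3|>\mu^{\kappa/4}$ are negligible. Since $m\ne0$, the integers
\[
p=-m_1-m_2,\qquad q_X=m_1+3m_2,\qquad q_Z=m_3
\]
are not all zero. We solve $P^0\bar h=-2F$. By \eqref{eq:L} it is then enough to arrange that $w=\Div^0\bar h\in\F^{r+C_0}$, and by \eqref{eq:bianchi} we know that $\Box^0w=-2\Div^0F$.

If $p=0$, then $P^0$ and $\Box^0$ are triangular matrices with diagonal entries $-\gamma^{AB}q_Aq_B$. Both are invertible, and we are done. If $p\ne0$, then
\begin{equation}\label{eq:ode}
P^0=2ip\Omega\,(\partial_v+i\omega+\Lambda),\qquad\omega=\omega_0+\frac{2\gamma^{XZ}q_Xq_Z+\gamma^{ZZ}q_Z^2}{2p\Omega},\qquad\omega_0=-\frac{2m_1m_2}{p},
\end{equation}
where $2\Omega\Lambda=M_0+M_1^Aq_A/p-iM_2/p$. Observe that $\omega_0$ is a constant. From $q_X=-p+2m_2=-3p-2m_1$ we get $|q_X/p|\lesssim1+|\omega_0|^{1/2}$. Hence $\omega-\omega_0$, $\Lambda$ and their derivatives are bounded by multiples of
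\[
\mu^{\kappa/2}+\mu^{\kappa/4}|\omega_0|^{1/2}.
\]
If $|\omega_0|>\mu^{\kappa'}$, the operator $\omega_0^{-1}(\partial_v+i(\omega-\omega_0)+\Lambda)$ lowers orders in $\F_\kappa$ by a fixed amount. Then $P^0$ and $\Box^0$ are invertible modulo negligible families, and again we are done.

If $|\omega_0|\le\mu^{\kappa'}$, we integrate along the rays from $t=0$. The function $\omega$ is real, and $\Lambda$ is block triangular with diagonal blocks independent of $m$. So the fundamental matrix is the product of a phase and a polynomial of degree at most four in $q/p$ and $1/p$. It has size at most $\mu^{C_0}$, and each derivative costs at most $\mu^{\kappa'}$. It remains to choose the initial values. Eliminating $\partial_v\bar h$ by means of the equation, we find
\begin{equation}\label{eq:gauge}
w_\nu=ip\Omega\,\bar h_{V\nu}+(\textrm{terms in $F$ and in components of $\bar h$ of larger weight}).
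\end{equation}
Thus, whatever the other initial values are, we can choose those of $\bar h_{VU}$, $\bar h_{VA}$, $\bar h_{VV}$, in this order, so that $w=0$ at $t=0$. The equation for $w$ then gives $w\in\F^{r+C_0}$. Summing over $m$ proves the model statement.

For the true operators we iterate. Suppose that $F_j\in\F^{s-j}$ and $\Div_gF_j=\Div_gF$, starting from $F_0=F$. Then $\Div^0F_j\in\F^r+\F^{s-j+C_0-H}$. Let $h_j$ be the model solution and $F_{j+1}=F_j-L_gh_j$. This tensor has the same divergence as $F$, and it lies in $\F^{r+C_0}+\F^{s-j-1}$ by the choice of $H$. If $r$ is finite we stop after finitely many steps. Otherwise we sum the $h_j$ asymptotically.
\end{proof}

For a few special modes we need estimates that are uniform in the frequency. Consider a family of tensors $W_k(\bx)$ on $\D\cap\{x\in\overline O,\ \rho\le c\}$ which is indexed by odd integers $k$ and by $g\in\B$, and is independent of $\mu$ and $\theta$. We call it \textsl{regular} if it is bounded in $\mathcal C^\infty$ and there is a constant tensor $W^\flat$, its \textsl{flat limit}, such that $W_k=W^\flat$ for $g=\eta$ and $W_k\to W^\flat$ as $g\to\eta$, uniformly in $k$. By interpolation, the convergence holds in every $\mathcal C^j$.

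Given a symmetric trace-free $2\times2$ matrix $e$, let $\mathsf W_j(e)$ be the constant tensor determined by $\mathsf W_{V\nu}=0$, $\mathsf W_{AB}=e_{AB}$ and $\zeta_j^{\nu'}\mathsf W_{\nu'\nu}=0$. Here the index is raised with the flat metric. This is a transverse traceless polarization for $\zeta_j$.

\begin{lem}\label{lem:regular}
\begin{enumerate}[(a)]
\item For $j=0,1,2$ there is a regular family $W_{j,k}(e)$, linear in $e$ and with flat limit $\mathsf W_j(e)$, such that $L^0(W_{j,k}e^{ik\varphi_j})=0$. The same holds for $j=3,4$ and $k=\pm1$.
\item Let $\varphi$ be the sum of two distinct phases among $\varphi_0,\varphi_1,\varphi_2$. Let $F_k$ be regular, with $\Div^0(F_ke^{ik\varphi})=0$. Then there is a regular $W_k$ with $L^0(W_ke^{ik\varphi})=k^2F_ke^{ik\varphi}$, and the trace reversal of $W^\flat$ is a multiple of $F^\flat$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that the phase has covector $\zeta$ with $q_Z=0$. As in \eqref{eq:ode}, the operator $P^0$ acts on amplitudes as $2ikp\Omega(\partial_v+ik\sigma+\Lambda_k)$. Here $2p\sigma$ is the flat norm of $\zeta$, and $\Lambda_k$ is regular with flat limit $0$.

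In (a) we have $\sigma=0$. Solve the homogeneous equation with the initial value $\mathsf W_j(e)$, corrected as in \eqref{eq:gauge}. After division by $k$ the coefficients of \eqref{eq:gauge} are regular, so the correction tends to zero as $g\to\eta$. For $j=3,4$ the same argument only requires continuous dependence on parameters.

In (b) we have $\sigma\ne0$, by \eqref{eq:res}. Conjugating by the fundamental matrix of $\partial_v+\Lambda_k$, we must solve $(\partial_v+ik\sigma)W=kf$ with $f$ regular. Let $\tilde f$ be a compactly supported extension of $f-f^\flat$, and take
\[
W=\frac{f^\flat}{i\sigma}+k\int_0^\infty e^{-ik\sigma v'}\tilde f(v-v')\,dv'.
\]
One integration by parts shows that this family is regular. The amplitude $w_k$ of $k^{-1}\Div^0\bar h$ is regular with flat limit $0$, and it solves a homogeneous equation $(\partial_v+ik\sigma+\Lambda_k')w_k=0$. Using this equation repeatedly, we see that $k^jw_k$ is regular with flat limit $0$ for every $j$. We cancel the initial value of $w_k$ by adding a homogeneous solution, as in \eqref{eq:gauge}. The derivatives of the fundamental matrix grow polynomially in $k$, so this correction is also regular with flat limit $0$.
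\end{proof}

\subsection{Sources without oscillation}\label{subs:mean}

In a layer which is thin compared to the tangential wavelength, the equations can be solved sideways.

\begin{lem}\label{lem:side}
Let $\kappa<\kappa_1<2$, and work on $\{\rho\le2\mu^{-\kappa_1}\}$. Let $F\in\F^s_\kappa$ be independent of $\theta$ and vanish for $\rho\le2\delta$, and let $\Div_gF\in\F_\kappa^r$. There is $h\in\F_\kappa^{s}$, independent of $\theta$ and vanishing for $\rho\le2\delta$, such that $L_gh-F\in\F_\kappa^{r+C}$.
\end{lem}

\begin{proof}
On this region the operator $\mathcal I=\int_{2\delta}^\rho$ lowers orders by $\kappa_1$. Write $P_g=\Omega(\partial_\rho^2+P_1\partial_\rho+P_2)$, where $P_j$ is a differential operator of degree $j$ in $u,v,z$. Then $\Omega^{-1}P_g\mathcal I^2=1+P_1\mathcal I+P_2\mathcal I^2$, and the last two terms lower orders by at least $\kappa_1-\kappa$. So $P_g$ is invertible, modulo negligible families, on tensors vanishing for $\rho\le2\delta$, and its inverse does not raise orders. The same holds for $\Box_g$. Take $\bar h=-2P_g^{-1}F$. By \eqref{eq:bianchi} we have $\Div_g\bar h\in\F_\kappa^r$, and \eqref{eq:L} gives the claim.
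\end{proof}

In the rest of the lens we use the Cauchy problem. For $\kappa\ge1$, let $\K^s$ be the space of families on the whole of $\D$ that are independent of $\theta$ and satisfy $|\partial^\alpha f|\lesssim\mu^{s+\kappa|\alpha|}$.

\begin{lem}\label{lem:cauchy}
There is $c_0>0$ with the following property. Suppose that
\[
\|g^\sharp-\eta\|_{\mathcal C^2}\le3c_0,\qquad\partial^2g^\sharp\in\K^0,\qquad\G(g^\sharp)\in\K^{-\nu}.
\]
If $F\in\K^s$ and $\Div_{g^\sharp}F\in\K^r$, there is $h\in\K^{s+C}$ with $L_{g^\sharp}h-F\in\K^{\max(r,s-\nu)+C}$.
\end{lem}

\begin{proof}
We first solve the constraints $(L_{g^\sharp}h-F)(\nabla t,\cdot)=0$ at $t=0$, with $h(\partial_t,\cdot)=0$ there. They involve only the spatial components of $h$ and $\partial_th$. For $g^\sharp=\eta$ their left-hand sides are multiples of $\partial_i\partial_j\sigma^{ij}$ and $\partial_i\pi^{ij}$, where $\sigma_{ij}=h_{ij}-h_{ll}\delta_{ij}$ and $\pi=\partial_t\sigma$. A right inverse of this flat operator is
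\[
K(f,Y)=\big(\delta^{ij}\Delta^{-1}f,\ \ \Delta^{-1}(\partial^iY^j+\partial^jY^i-\delta^{ij}\partial_lY^l)\big).
\]
It commutes with derivatives and maps $L^2_{\mathrm{comp}}$ to $H^2_{\mathrm{loc}}\times H^1_{\mathrm{loc}}$. Extend the source, and the differences between the coefficients and their flat values, to functions supported in a fixed ball of $\R^3$. The composition of the constraint operator with $K$ is then within a multiple of $c_0$ of the identity on $L^2$ of that ball, so it is invertible. The coefficients lie in $\K^0$. Differentiating the equation therefore shows, by induction, that each derivative of the solution costs $\mu^\kappa$ in $L^2$.

Next choose the remaining components of $\partial_th$ so that $w=\Div_{g^\sharp}\bar h$ vanishes at $t=0$, and solve $P_{g^\sharp}\bar h=-2F$ in $\D$. The energy estimate has a constant which depends only on the $\mathcal C^2$ norm of $g^\sharp$. After commuting with $\partial^\alpha$, the terms of top order have bounded coefficients and the others are controlled by induction. The Sobolev inequality gives $h\in\K^{s+C}$.

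By \eqref{eq:L}, $2(L_{g^\sharp}h-F)=\mathscr L_wg^\sharp-(\Div_{g^\sharp} w)g^\sharp$. The constraints therefore imply that $w$ has zero Cauchy data. Taking the divergence gives a wave equation for $w$ with source $2\Div_{g^\sharp}(L_{g^\sharp}h-F)$. By the linearized Bianchi identity, $\Div_{g^\sharp}L_{g^\sharp}h$ is bilinear in the one-jets of $h$ and $\G(g^\sharp)$. A second energy estimate concludes the proof.
\end{proof}

\subsection{The interaction of three plane waves}\label{subs:three}

We now check that the resonance \eqref{eq:res} is active for both polarizations of the third wave. Recall the reduction of \cite{Mon86}. A metric independent of $Z$ can be written as $e^{-2\phi}\tg+e^{2\phi}(dZ+\mathsf A)^2$, where $\tg$ is three-dimensional. Up to terms quadratic in $\mathsf A$, the vacuum equations are
\begin{equation}\label{eq:U1}
Ric_{\tg}=2\,d\phi\otimes d\phi,\qquad\Box_{\tg}\phi=0,\qquad d(e^{4\phi}*_{\tg}d\mathsf A)=0 .
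\end{equation}
Let $\epsilon_0,\epsilon_1,\epsilon_2$ be commuting formal variables with $\epsilon_j^2=0$, and let $\se_j=\epsilon_je^{i\zeta_j\cdot\bX}$.

\begin{proposition}[Basic nondegeneracy]\label{pro:three}
Suppose that the formal metric
\[
2\,dU\,dV+dX^2+dZ^2+\sum_jW_j\se_j+\sum_{i<j}W_{ij}\se_i\se_j+W_{012}\,\se_0\se_1\se_2,
\]
with constant tensors $W$, is vacuum. Assume that $W_1,W_2,W_{12}$ are invariant under $Z\mapsto-Z$, that $(W_1)_{ZZ}=(W_2)_{ZZ}=2$, and that $W_0=\mathsf W_0(e)$. Then $e=0$.
\end{proposition}

\begin{proof}
The form $\mathsf A$ is divisible by $\epsilon_0$, so \eqref{eq:U1} holds exactly. All the frequencies in $e^{4\phi}*d\mathsf A$ are nonzero. Hence this closed form equals $d\psi$, for a polynomial $\psi$ in the $\se_j$ which is divisible by $\epsilon_0$, and
\begin{equation}\label{eq:psi}
\Box_{\tg}\psi-4\langle d\phi,d\psi\rangle_{\tg}=0.
\end{equation}
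To first order, $\phi=\sum\alpha_j\se_j$ and $\psi=\beta\se_0$. Here $\alpha_1=\alpha_2=1$ and $\alpha_0=e_{ZZ}/2$. The $VX$-component of $d\mathsf A$ shows that $\beta=0$ forces $e_{XZ}=0$. So we must prove that $\alpha_0=\beta=0$.

In dimension three, a plane wave with vanishing linearized Ricci tensor is pure gauge. After a formal change of coordinates, $\tg$ therefore has no terms of first order, and its terms of second order are the solutions $K_{ij}\se_i\se_j$ of \eqref{eq:U1} in harmonic gauge:
\[
K_{ij}=-\frac{2\alpha_i\alpha_j}{s_{ij}}(\zeta_i\otimes\zeta_j+\zeta_j\otimes\zeta_i).
\]
The covectors $\zeta_i+\zeta_j$ are not null, so $\phi$ has no terms of second order. The covector $dV$ is null, so the terms of third order in $\phi$ and $\psi$ drop out of the equations. The coefficient of $\se_0\se_1\se_2$ in $\Box_{\tg}\phi$ is thus
\[
\alpha_0K_{12}(\zeta_0,\zeta_0)+K_{01}(\zeta_2,\zeta_2)+K_{02}(\zeta_1,\zeta_1)=-4\alpha_0\Big(\frac{s_{01}s_{02}}{s_{12}}+\frac{s_{02}s_{12}}{s_{01}}+\frac{s_{01}s_{12}}{s_{02}}\Big)=18\,\alpha_0 .
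\]
At second order, \eqref{eq:psi} says that the coefficient of $\se_0\se_j$ in $\psi$ is $2\beta$, for $j=1,2$. The coefficient of $\se_0\se_1\se_2$ in \eqref{eq:psi} is then
\[
\beta K_{12}(\zeta_0,\zeta_0)+8\beta(s_{01}+s_{12})+8\beta(s_{02}+s_{12})=-14\,\beta .
\]
Both coefficients must vanish.
\end{proof}

We shall also use Isaacson's formula \cite{Isa68}. Let $\zeta$ be null, and let $W\cos(\zeta\cdot\bX)$ be a real solution of the flat linearized equations which is not pure gauge. Then the mean over the phase of the quadratic part of $\G$, evaluated on this solution, is a nonzero multiple of $\zeta\otimes\zeta$.

\subsection{Screens}\label{subs:screen}

Let $n$ be a large integer and set
\[
a=\mu^{-4n},\qquad\tau=\mu^{-2n}.
\]
The exponents $C_0$ and $C$ never depend on $n$. Let $\HH^s\subset\F^s$ be the space of real symmetric tensors which vanish for $\rho\le2\delta$ and are independent of $\theta$ outside $I$. We extend them by zero to $\D$.

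\begin{definition}\label{def:screen}
A \textsl{screen} for $g\in\B$ is a family $\Pi\in a\HH^C$ which on $I$ has the form $\Pi=ag_1+a^2g_2+O(a^3\mu^C)$, with real $g_1,g_2\in\F^C$ satisfying the following conditions.
\begin{enumerate}[(S1)]
\item The coefficients of $\lambda$ and $\lambda^2$ in $\G(g+\lambda g_1+\lambda^2g_2)$ are negligible.
\item With amplitudes independent of $\theta$,
\[
g_1=\sum_{j=1,2}\ \sum_{k\ \mathrm{odd},\ |k|\le\mu^2}W_{j,k}e^{ik\varphi_j}+\tau\sum_{j=3,4}\ \sum_{k=\pm1}W_{j,k}e^{ik\varphi_j}.
\]
\item Let $W_{12,k}$ be the coefficient of $e^{ik(\varphi_1+\varphi_2)}$ in $g_2$, for odd $k$ with $|k|\le\mu^2$. On $J$, the boosted components of $W_{j,k}$ and $W_{12,k}$ agree modulo $\F^{C_0-H}$ with regular families which solve the model equations corresponding to (S1).
\item The flat limits $W_j^\flat$ are real and not pure gauge, and $W_1^\flat,W_2^\flat,W_{12}^\flat$ satisfy the hypotheses of Proposition \ref{pro:three}.
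\end{enumerate}
\end{definition}

Only two choices of regular families will occur, namely those of Lemmas \ref{lem:screen} and \ref{lem:flat}. They do not depend on $n$. Expand on $I$
\[
L_{g+\lambda g_1+\lambda^2g_2}=L_0+\lambda L_1+\lambda^2L_2+\cdots,\qquad L_0=L_g .
\]
By (S1) and the linearized Bianchi identity, $L_0h_0\equiv0$ implies $\Div_gL_1h_0\equiv0$. If in addition $L_0h_1+L_1h_0\equiv0$, then $\Div_g(L_1h_1+L_2h_0)\equiv0$.

The next proposition is the key step. It shows that a screen removes the obstruction of Proposition \ref{pro:holmgren}.

\begin{proposition}\label{pro:antenna}
Assume that $\B$ is close enough to $\eta$, and let $\Pi$ be a screen for $g$. Let $F\in\F^s$ be independent of $\theta$ and supported in $J$, with $\Div_gF\in\F^r$. Then there are $h_0\in\F^{s+C}$ and $h_1,h_2\in\tau^{-1}\F^{s+C}$, supported in $J$, such that
\[
L_0h_0\equiv0,\qquad L_0h_1+L_1h_0\equiv0,\qquad L_0h_2+L_1h_1+L_2h_0-F\in\F^{r+C}.
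\]
\end{proposition}

\begin{proof}
We use boosted components and complex tensors. Real parts can be taken at the end. All the operations below preserve supports in $x$. We write $L_1^0,L_2^0$ for the model operators formed with the regular families of (S3).

\textsl{Step 1: the model sources.} Let $e$ be trace-free and put $h_{0,k}=k^{-2}W_{0,k}(e)e^{ik\varphi_0}$, as in Lemma \ref{lem:regular}(a). Its Fourier mode is $(-k,-k,0)$. Adding a mode of $g_1$ to it never gives zero. Adding two modes of $g_1$ gives zero only if they are $(k,0,0)$ and $(0,k,0)$. By Lemma \ref{lem:regular}(b) there is $h_{1,k}$ such that $L^0h_{1,k}$ cancels the two terms of $L_1^0h_{0,k}$ with phases $k(\varphi_0+\varphi_1)$ and $k(\varphi_0+\varphi_2)$. For a symmetric $2\times2$ matrix $S=e+f\,\mathrm{Id}$, put also $h_{2,k}=k^{-2}fe^{ikv}dU^2$. Then
\[
\langle L^0h_{2,k}+L_1^0h_{1,k}+L_2^0h_{0,k}\rangle=e^{ikv}\,\mathsf m_kS,
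\]
where $\mathsf m_k$ is a regular family of linear maps. The only part of $g_2$ which enters is $W_{12,k}$.

The tensor $e^{iv}\mathsf m^\flat S$ is divergence-free for the flat metric, so $(\mathsf m^\flat S)_{U\nu}=0$. We claim that $S\mapsto(\mathsf m^\flat S)_{AB}$ is an isomorphism. If $S$ is in the kernel, then only the components $VA$ and $VV$ are left. A further plane wave of frequency $dV$ removes them, by (M2). The flat limits of all the amplitudes now form a metric as in Proposition \ref{pro:three}, and so $e=0$. In that case $(\mathsf m^\flat S)_{AB}=\frac12f\delta_{AB}$, and $f=0$ as well.

There is a second kind of source. For $\mathsf d\in\mathbb C^4$ let
\[
h_{\mathsf d}=\sum_{k=\pm1}\Big(\sum_{j=1,2}\mathsf d_jW_{j,k}e^{ik\varphi_j}+\tau^{-1}\sum_{j=3,4}\mathsf d_jW_{j,k}e^{ik\varphi_j}\Big),
\]
with the regular amplitudes of (S3). Then $L^0h_{\mathsf d}=0$ and $\langle L_1^0h_{\mathsf d}\rangle=\mathsf n\mathsf d$, where $\mathsf n$ is regular. By Isaacson's formula, $\mathsf n^\flat\mathsf d=\sum c_j\mathsf d_j\,\zeta_j\otimes\zeta_j$ with $c_j\neq0$. Since $\zeta_1,\dots,\zeta_4$ are independent, the map $\mathsf d\mapsto(\mathsf n^\flat\mathsf d)_{U\nu}$ is an isomorphism.

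\textsl{Step 2: choice of the coefficients.} We look for $S_k$ and $\mathsf d$, depending on $(u,x,z)$, such that
\begin{equation}\label{eq:match}
R=\sum_{k\ \mathrm{odd}}e^{ikv}\mathsf m_kS_k+\mathsf n\mathsf d-F\qquad\textrm{satisfies}\qquad R_{AB}=0,\quad R_{U\nu}|_{t=0}=0 .
\end{equation}
Note that $|v|\le1/\sqrt2$ in $\D$. Extend $F$, $\mathsf n$ and $\mathsf m_k-\mathsf m^\flat$ to functions supported in $|v|<1$, and put $\mathsf m_k=\mathsf m^\flat$ for $|k|>\mu^2$. Expand $R_{AB}$ on $|v|<\pi/2$ in the orthogonal basis $e^{ikv}$, $k$ odd. For each ray, \eqref{eq:match} becomes a linear equation for $((S_k),\mathsf d)\in\ell^1\oplus\mathbb C^4$. When $g=\eta$ it is triangular: the second condition determines $\mathsf d$, and then the first determines $(S_k)$. For $g$ close to $\eta$ it is a small perturbation of this system in operator norm, hence invertible.

By regularity, the $k'$-th coefficient of $e^{ikv}\mathsf m_k$ decays faster than any power of $|k-k'|$, uniformly in $k$, and so do its derivatives in $(u,x,z)$. Give $\ell^1$ the weight $(1+|k|/\mu^\kappa)^j$. This increases the norms of the blocks of the perturbation, and of the flat inverse, by at most a multiple of $\mu^{-\kappa}$. So the inverse is bounded in each of these weighted spaces once $\mu$ is large. We may now differentiate the equation in $(u,x,z)$. A derivative of the evaluation at $t=0$, that is at $v=u$, costs a factor $k$, which is controlled by the weights. We obtain
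\[
(1+|k|/\mu^\kappa)^jS_k\in\F^{s+C_0}\quad\textrm{for all }j,\qquad\mathsf d\in\F^{s+C_0}.
\]
Since $\kappa<2$, the terms with $|k|>\mu^2$ are negligible, and we drop them.

\textsl{Step 3: the true operators.} Form $h_{0,k},h_{1,k},h_{2,k}$ with $S=S_k$. Their sums over $k$ lie in $\F^{s+C_0}$. By Lemma \ref{lem:osc} we can correct $\sum h_{0,k}$ by an element of $\F^{s+C_0-H}$ with the same modes, so as to get $h_0$ with $L_0h_0\equiv0$. The tensor $L_1h_0+L_0\sum h_{1,k}$ has zero mean and negligible divergence. Its modes $(-k,0,0)$ and $(0,-k,0)$ lie in $\F^{s+C_0-H}$. Apply Lemma \ref{lem:osc} separately to these modes and to the others, and obtain $h_1$ with $L_0h_1+L_1h_0\equiv0$. Correct each term of $h_{\mathsf d}$ as we corrected $\sum h_{0,k}$, and add the result to $h_1$. Finally, let $h_2$ be the sum of $\sum h_{2,k}$ and of a tensor, given by Lemma \ref{lem:osc}, which cancels the oscillating part of $L_1h_1+L_2h_0$.

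Modulo negligible terms, $F'=F-(L_0h_2+L_1h_1+L_2h_0)$ is independent of $\theta$ and has the same divergence as $F$. By the count of modes in Step 1, $F'+R\in\F^{s+C_0-H}$. Put $s'=\max(r,s-H)+C_0$. Then $F'_{AB}$, $F'_{U\nu}|_{t=0}$ and $\Div^0F'$ have order $s'$. By (M1), so does $F'_{U\nu}$. By (M2) we can add to $h_2$ a tensor independent of $\theta$ so that all the components of $F'$ have order $s'$.

We have thus replaced $F$ by a source in $\F^{r+C_0}+\F^{s-1}$ with the same divergence, up to negligible terms. Iterate as at the end of the proof of Lemma \ref{lem:osc}.
\end{proof}

\subsection{The linearized problem with a screen}

We combine the previous results for a family of metrics $G$ with the following properties.
\begin{enumerate}[(G1)]
\item $G-g^\sharp\in\F^{-4n+C}$, where $g^\sharp$ satisfies the hypotheses of Lemma \ref{lem:cauchy} with $\nu=3n$.
\item On $\{\rho\le2/\mu\}$ one has $G-g-\Pi\in\F^{-16n}$, where $g\in\B$ and $\Pi$ is a screen for $g$.
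\end{enumerate}

\begin{proposition}\label{pro:linear}
Let $\kappa\ge1$. If $F\in\HH^s$ and $\Div_GF\in\F^{s-2n}$, there is $h\in\HH^{s+8n+C}$ such that $L_Gh-F\in\F^{s-2n+C}$.
\end{proposition}

\begin{proof}
Call a family \textsl{small} if it lies in $\F^{s-2n+C}$. On tensors in $\F^{s+C}$, the operators $L$ and $\Div$ of $G$ agree with those of $g^\sharp$ up to small terms. Where $\rho\le2/\mu$ they also agree with those of $g$. In particular $\langle F\rangle$ and $F-\langle F\rangle$ both have small divergence. The latter is supported in $I$ and is handled by Lemma \ref{lem:osc}.

Apply Lemma \ref{lem:side} to $\langle F\rangle$, with $\kappa_1$ slightly larger than $\kappa$, and call the solution $h'$. Let $\chi_1(\rho)$ equal $1$ for $\rho\le\mu^{-\kappa_1}$ and $0$ for $\rho\ge2\mu^{-\kappa_1}$. Up to a small term, $\langle F\rangle-L_G(\chi_1h')$ equals
\[
F_1=(1-\chi_1)\langle F\rangle-[L_g,\chi_1]h'.
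\]
This tensor has small divergence and is supported in $\{\rho\ge\mu^{-\kappa_1}\}$. Hence it belongs to $\K^{s+C}$, with exponent $\kappa_1$. Let $h''$ be the corresponding solution given by Lemma \ref{lem:cauchy}. Let $\chi_2(\rho)$ equal $0$ for $\rho\le3\delta$ and $1$ for $\rho\ge4\delta$. Up to a small term, $F_1-L_G(\chi_2h'')$ equals $F_2=-[L_g,\chi_2]h''$. This tensor is supported in $J$, is independent of $\theta$, and has small divergence.

Apply Proposition \ref{pro:antenna} to $F_2$, and set
\[
h'''=a^{-2}h_0+a^{-1}h_1+h_2\in\HH^{s+8n+C}.
\]
By (G2) and Taylor's formula,
\[
L_Gh'''=L_0h_2+L_1h_1+L_2h_0+O\big((a\tau^{-1}+a^{-2}\mu^{-16n})\mu^{s+C}\big).
\]
Since $a\tau^{-1}=\mu^{-2n}$, this differs from $F_2$ by a small term. The sum of the four contributions is the required $h$.
\end{proof}

\section{The Newton scheme}\label{sec:nonlin}

Here $\Gamma\ge10$ is an absolute constant, to be fixed in the proof of Proposition \ref{pro:step}. The exponents $C$ do not depend on it. We always assume that $n\ge n_0$, where $n_0$ is large compared to $\Gamma$ and to these exponents.

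\subsection{Construction of screens}

On a curved background, a screen can be made invisible from the side of the face.

\begin{lem}\label{lem:screen}
Every $g\in\B$ has a screen $\Pi_{\mu,n}[g]$, with exponent $\kappa<1/\Gamma$, which is supported in $\{\rho\le2\mu^{-1/\Gamma}\}$ and satisfies $\G(g+\Pi_{\mu,n}[g])\equiv0$ on $\{\rho\le\mu^{-1/\Gamma}\}$.
\end{lem}

\begin{proof}
Take the amplitudes $W_{j,k}(e)$ of Lemma \ref{lem:regular}(a), with $e=\operatorname{diag}(-2,2)$. Let $W_{12,k}$ be the solution, given by Lemma \ref{lem:regular}(b), of the model equation of second order. For negative $k$ use complex conjugates. Then (S4) holds.

Let $\chi(\rho/\delta)$ be supported in $I$ and equal to $1$ on $J$. Multiply the two sums in (S2) by $\chi$ and correct each of them by Lemma \ref{lem:osc}, so that $L_gg_1\equiv0$. The corrections lie in $\F^{C_0-H}$. The quadratic part of $\G$, evaluated on $g_1$, has negligible divergence by the Bianchi identity. We cancel it by $L_gg_2$. For the modes $(k,k,0)$ in (S3) we use $\chi^2W_{12,k}$, again corrected by Lemma \ref{lem:osc}. For the other nonzero modes we use Lemma \ref{lem:osc} directly. For the mean we use Lemma \ref{lem:side} with $\kappa_1=1/\Gamma$. Now (S1)--(S3) hold, and $\Pi=ag_1+a^2g_2$ leaves an error $O(a^3\mu^C)$ on $\{\rho\le2\mu^{-1/\Gamma}\}$.

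Suppose that $\Pi\in a\HH^C$ and $\G(g+\Pi)\in\HH^s$ on this region, with $s\le-12n+C$. By the Bianchi identity, $\Div_g\G(g+\Pi)\in a\F^{s+C}$. Lemmas \ref{lem:osc} and \ref{lem:side} give a correction in $\HH^{s+C}$, after which the error lies in $a\HH^{s+C}\subset\HH^{s-1}$. Sum these corrections asymptotically, keeping $\kappa<1/\Gamma$. Finally, cut off between $\rho=\mu^{-1/\Gamma}$ and $\rho=2\mu^{-1/\Gamma}$.
\end{proof}

The last cutoff creates an error of size roughly $a^2$. Since Proposition \ref{pro:linear} loses a factor $a^{-2}$, Newton's method with this screen can only absorb errors much smaller than $a^4$. To start the iteration we therefore need one screen which is almost invisible from both sides.

\begin{lem}\label{lem:flat}
The metric $\eta$ has a screen $\Pi^\flat_{\mu,n}$, with exponent $\kappa<1$, which is supported in $\{\rho\le7\delta\}$ and satisfies $\G(\eta+\Pi^\flat_{\mu,n})=O(\tau a^4\mu^C)$ everywhere.
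\end{lem}

\begin{proof}
Call a family even or odd according to its parity under $\theta\mapsto\theta+(\pi,\pi,0)$. Odd families have zero mean.

We first solve the first two equations of \eqref{eq:U1} in the variables $(u,v,x)$, on $\{\rho\le7\delta\}$, with an error $O(a^5\mu^C)$. We take
\[
\phi=a\phi_1+a^3\phi_3,\qquad\tg=2\,du\,dv+dx^2+a^2\tg_2+a^4\tg_4,
\]
where $\phi$ is odd and supported in $I$, and $\tg$ is even. Lemmas \ref{lem:osc} and \ref{lem:side} hold, with the same proofs, for the flat metric in dimension three. The first of them also holds for the scalar wave equation, with no condition on the divergence.

Let $\phi_1$ be $\chi\sum_k(e^{ik\varphi_1}+e^{ik\varphi_2})$, with $\chi$ and $k$ as before, corrected so that $\Box\phi_1\equiv0$. The source for $\tg_2$ is even and has negligible divergence. We solve for $\tg_2$ as we did for $g_2$, using the tensor $K_{12}$ of Proposition \ref{pro:three} as model amplitude. The source for $\phi_3$ is odd and supported in $I$, so $\phi_3$ can be taken odd and supported in $I$. The source for $\tg_4$ is even and has negligible divergence, by the Bianchi identity and the equation for $\phi$. This gives $\tg_4$.

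The Einstein tensor of $\bar g=e^{-2\phi}\tg+e^{2\phi}dz^2$ is $O(a^5\mu^C)$. For $5\delta\le\rho\le7\delta$ we have $\phi=0$, so $\bar g$ is the product of a line with a three-dimensional metric independent of $\theta$. Its full curvature tensor is therefore $O(a^5\mu^C)$ in that convex region. Choose an orthonormal coframe close to $d\bx$ at one point, and transport it along straight segments. The connection forms are radial integrals of the curvature, so the coframe is closed up to $O(a^5\mu^C)$. The Poincar\'e lemma yields $Y=O(a^2\mu^C)$ with
\[
\bar g=(\mathrm{id}+Y)^*\eta+O(a^5\mu^C).
\]
Cut off both $Y$ and the remainder in this formula. We obtain a metric $\eta+\Pi^{(0)}$, with $\Pi^{(0)}$ supported in $\{2\delta\le\rho\le7\delta\}$, whose Einstein tensor is $O(a^5\mu^C)$ everywhere.

Repeat this construction on a slightly larger domain, with $\tau a$ in place of $a$ and with $\chi(e^{i\varphi_1}+e^{-i\varphi_1})$ as leading term. Only boundedly many modes occur in $\phi$ and $\tg$. Pull the result back by the two Lorentz transformations
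\[
(U,V,X,Z)\mapsto(U\mp Z-V/2,\ V,\ X,\ Z\pm V).
\]
They preserve $x$, they are within a multiple of $\hbar$ of the identity in the coordinates $\bx$, and they turn $\varphi_1$ into $\varphi_3$ and $\varphi_4$. Call the resulting tensors $\Pi^{(3)}$ and $\Pi^{(4)}$.

It remains to correct the cross terms in $\G(\eta+\Pi^{(0)}+\Pi^{(3)}+\Pi^{(4)})$, all of which carry a factor $\tau$. Outside $I$ they are $O(\tau^2a^4\mu^C)$. In $I$ we expand in powers of $a$, regarding $\tau$ as a parameter. The coefficient of $a^j$ has the parity of $j$. The coefficient of $a^2$ has zero mean, because no two of the three summands share a mode at first order. It has negligible divergence, so Lemma \ref{lem:osc} removes it by an even correction, which contains no mode $(k,k,0)$. After that, the coefficient of $a^3$ is odd and has negligible divergence, and we remove it in the same way. The remaining error is $O(\tau a^4\mu^C)$. Conditions (S1)--(S4) hold by construction, with constant regular families.
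\end{proof}

\subsection{Iterative solution}

We may assume that $\|\cg-\eta\|_{\mathcal C^2}\le c_0$ for all $\cg\in\B$.

\begin{definition}\label{def:approx}
Let $\cg\in\B$. A \textsl{$(\mu,n)$-approximation} is a pair $(\Pi,b)$ with the following properties.
\begin{itemize}
\item Either $\Pi=\Pi_{\mu,n}[\cg]$, or else $\Pi=\Pi^\flat_{\mu,n}$ and $\|\cg-\eta\|_{\mathcal C^2}\le\mu^{-18n}$.
\item $b$ is a smooth symmetric tensor on $\D$, independent of $\theta$ and supported in $\{\rho\ge\mu^{-1/2}\}$, with $\|b\|_{\mathcal C^{20n}}\le\mu^n$.
\item $|\G(\cg+\Pi+b)|\le\mu^{-17n}$ on $\D\times\T^3$.
\end{itemize}
\end{definition}

In what follows, the $\mathcal C^j$ norm of a function of $(\bx,\theta)$ is that of its restriction to $\theta=\theta(\bx)$. For $f\in\F^s$ it is bounded by a multiple of $\mu^{s+Cj}$.

\begin{proposition}\label{pro:step}
For every $n\ge n_0$ there is $\mu_n$ with the following property. Let $(\Pi,b)$ be a $(\mu,n)$-approximation with $\mu\ge\mu_n$ and $\|b\|_{\mathcal C^2}\le c_0$, and let $n'\in\{n,n+1\}$. Then there is a $(\mu^\Gamma,n')$-approximation $(\Pi',b')$ such that
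\begin{equation}\label{eq:incr}
\|\Pi\|_{\mathcal C^j}+\|b'-b\|_{\mathcal C^j}\le\mu^{-1}\qquad\textrm{for }j\le n/\Gamma.
\end{equation}
\end{proposition}

\begin{proof}
We regard $\cg$ and $b$ as parameters of our families, so that all the estimates are uniform in them.

\textsl{Smoothing.} Extend $b$ beyond $\D$. Convolve it, at scale $1/\mu$, with a compactly supported kernel of unit integral whose moments of orders $1,\dots,20n$ vanish. The result $b^\sharp$ is supported in $\{\rho\ge\frac12\mu^{-1/2}\}$ and satisfies
\begin{equation}\label{eq:moll}
\|b^\sharp-b\|_{\mathcal C^j}\lesssim\mu^{j-19n}\quad(j\le20n),\qquad\|b^\sharp\|_{\mathcal C^{j+2}}\lesssim\mu^j\quad(j\ge0).
\end{equation}
Put $g^\sharp=\cg+b^\sharp$. Since $|\G(g^\sharp)|\lesssim a\mu^C$, interpolation shows that $g^\sharp$ satisfies the hypotheses of Lemma \ref{lem:cauchy} with $\nu=3n$.

\textsl{The next screen.} Let $\mu'=\mu^\Gamma$ and $\Pi'=\Pi_{\mu',n'}[\cg]$. The oscillations of $\Pi'$ are confined to $\{\rho\le5\mu^{-2\Gamma}\}$. So on $\{\rho\ge\delta\}$, where we now work, $\Pi'$ is a function of $\bx$ alone. Its exponent with respect to $\mu'$ is less than $1/\Gamma$. With respect to $\mu$ it therefore belongs to $\F_1^{-\Gamma(4n-C)}\subset\F_1^{-20n}$. Set
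\[
G=g^\sharp+\Pi+\Pi'.
\]
Then (G1) holds. Condition (G2) holds with $g=\cg$ in the first case of Definition \ref{def:approx}. In the second case it holds with $g=\eta$, by interpolation. Moreover $|\G(G)|\lesssim\mu^{-17n}$, so $\G(G)\in\F_1^{1-17n}$. For $\rho\le2\delta$ we have $G=\cg+\Pi'$, and $\G(\cg+\Pi')$ is negligible for $\rho\le1/\mu$ by Lemma \ref{lem:screen}. Hence $\G(G)\in\HH^{1-17n}$ up to a negligible term, which we disregard.

\textsl{Newton's method.} Suppose that $h\in\HH^{-9n+C}$ and that $\G(G+h)\in\HH^s$, with $s\le1-17n$. This is true for $h=0$. By the Bianchi identity for $G+h$,
\[
\Div_G\G(G+h)\in\F^{s-9n+C}\subset\F^{s-2n}.
\]
Proposition \ref{pro:linear} gives $\dot h\in\HH^{s+8n+C}$ with $L_G\dot h+\G(G+h)\in\F^{s-2n+C}$. The remainder $\G(G+h+\dot h)-\G(G+h)-L_G\dot h$ has order at most $(s+8n)-9n+C$. Therefore $\G(G+h+\dot h)\in\HH^{s-1}$. We sum the corrections asymptotically, keeping $\kappa<2$, and obtain
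\[
h\in\HH^{-9n+C},\qquad\G(G+h)\equiv0.
\]

\textsl{Conclusion.} Let $b'$ be the restriction of $b^\sharp+\Pi+h$ to $\theta=\theta(\bx)$. It is supported in $\{\rho\ge\mu^{-2}\}\subset\{\rho\ge\mu'^{-1/2}\}$. The Einstein tensor of $\cg+\Pi'+b'$ is smaller than any power of $\mu^{-1}$. For $\rho\ge\delta$ we have just proved this, and for $\rho\le\delta$ it follows from Lemma \ref{lem:screen}. Finally,
\[
\|\Pi\|_{\mathcal C^j}+\|b'-b^\sharp\|_{\mathcal C^j}\lesssim\mu^{-4n+C(j+1)}\qquad\textrm{for all }j,
\]
where $C\ge1$ does not depend on $\Gamma$. Choose $\Gamma=22C$. Together with \eqref{eq:moll}, this estimate gives $\|b'\|_{\mathcal C^{20n'}}\le\mu^{\Gamma n'}$ and \eqref{eq:incr}, as soon as $\mu$ is large.
\end{proof}

\subsection{Convergence of the iteration}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
We may assume that $l\ge2$. Fix $n^{(0)}\ge\max(n_0,\Gamma l)$. Then fix $\mu^{(0)}\ge\mu_{n^{(0)}}$ so large that the numbers $\mu^{(j)}=(\mu^{(0)})^{\Gamma^j}$ satisfy
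\[
\sum_{j\ge0}1/\mu^{(j)}<\min(c_0,\varepsilon/2),
\]
and that the error in Lemma \ref{lem:flat}, which is $O(\mu^{-18n+C})$, is at most $\frac12\mu^{-17n}$ for $(\mu,n)=(\mu^{(0)},n^{(0)})$. These choices do not depend on $\cg\in\B$. If $\cg=\cg_i$ with $i$ large, then $\|\cg-\eta\|_{\mathcal C^l}<\varepsilon/2$, and $(\Pi^\flat,0)$ is a $(\mu^{(0)},n^{(0)})$-approximation.

Apply Proposition \ref{pro:step} repeatedly, to obtain $(\mu^{(j)},n^{(j)})$-approximations $(\Pi_j,b_j)$. At each step we take $n'=n+1$ if $\mu^\Gamma\ge\mu_{n+1}$, and $n'=n$ otherwise. Thus $\mu^{(j)}\ge\mu_{n^{(j)}}$ for every $j$, and $n^{(j)}\to\infty$. The bound $\|b_j\|_{\mathcal C^2}\le c_0$ persists by \eqref{eq:incr}.

By \eqref{eq:incr} again, $b_j$ converges in $\mathcal C^\infty(\D)$ to a tensor $b$ with $\|b\|_{\mathcal C^l}<\varepsilon/2$, and $\Pi_j\to0$ in $\mathcal C^\infty(\D)$. Since $\G(\cg+\Pi_j+b_j)\to0$ uniformly, the metric $\hat g=\cg+b$ is vacuum. Every $b_j$ vanishes where $x\notin O$, and hence so does $b$.
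\end{proof}

\section{Shielded $N$-body spacetimes}\label{sec:Nbody}

The $N$-body data of \cite{CS16} are obtained by placing localized solutions in disjoint cones. We now place whole spacetimes in disjoint slabs.

Let $\ell$ be a timelike line through the origin of $\R^4$, and let $r$ be the Euclidean distance from $\ell$. An \textsl{isolated body along $\ell$} is a spacetime with an exterior region, identified with $\{r>r_0\}$, in which the metric is vacuum and satisfies
\[
|\partial^\alpha(g-\eta)|\le C_\alpha r^{-p-|\alpha|}\qquad\textrm{for some $p>0$ and all $\alpha$.}
\]
Nothing is assumed about the rest of the spacetime, which may contain matter or black holes. Boosted Kerr spacetimes are examples, and so is Minkowski space.

Consider isolated bodies $g_1,\dots,g_N$ along lines $\ell_1,\dots,\ell_N\subset\{x=0\}$, and points $q_1,\dots,q_N\in\R^4$ with $x$-coordinates $c_1<\dots<c_N$. The $i$-th body will follow the line $dq_i+\ell_i$, where $d$ is a large scale factor. Up to a Lorentz transformation, this covers any number of bodies at rest in distinct positions. It also covers any two bodies whose lines do not meet.

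\begin{theorem}\label{thm:Nbody}
Let $T>0$ and $0<w<\frac12\min_i(c_{i+1}-c_i)$. For all large $d$ there is a vacuum metric $\hat g$ on the ball $\{|\bx|\le Td\}\subset\R^4$, with the closed tubes of radius $r_0$ about the lines $dq_i+\ell_i$ removed, such that
\[
\hat g=g_i(\,\cdot-dq_i)\qquad\textrm{wherever }\ |x-dc_i|\le wd,\qquad i=1,\dots,N.
\]
In particular, the interiors of the bodies can be put back unchanged.

Suppose in addition that $T$ is so large that the lines $q_i+\ell_i$ meet $\{t=0\}$ inside $\{|\bx|<T/4\}$. Then the data induced on $\{t=0,\ |\bx|<Td/2\}$ extend outward to smooth vacuum data which are exactly Schwarzschild near infinity.
\end{theorem}

\begin{proof}
Rescale by $1/d$. The metrics with components $g_i(d(\bx-q_i))$ are vacuum away from the bodies. As $d\to\infty$ they converge to $\eta$, with all derivatives, on $\{|x-c_i|\ge w\}$. For each $i<N$ fix a closed slab inside $\{c_i+w<x<c_{i+1}-w\}$. After a fixed dilation and translation, Theorem \ref{thm:main} glues the $i$-th metric to the next one inside this slab, over the whole ball $\{|\bx|\le T\}$, once $d$ is large. Outside these slabs we keep the given metrics. Scaling back proves the first assertion.

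For the second we use the obstruction-free gluing of Czimek and Rodnianski \cite{CR22}, in the form given in \cite[Theorem 1.7 and Remark 1.9]{MOT23}. Taking as outer data a Schwarzschild slice of small fixed positive mass, that theorem states the following. Smooth vacuum data on the annulus of radii $1$ and $2$ which are close enough to the flat data in $H^2\times H^1$ extend outward to smooth vacuum data that coincide with this Schwarzschild slice outside a ball. In the first part of the proof we may take $l=3$ and $\varepsilon$ as small as we wish. For large $d$, the rescaled data on the annulus of radii $T/4$ and $T/2$ then satisfy this hypothesis.
\end{proof}

\begin{remark}
Take $N=2$, with $g_1$ a Kerr black hole and $g_2=\eta$. An observer in the second slab, at a distance of order $d$ from the black hole, can exchange as many light signals with its vicinity as we wish, provided that $T$ is large. During all that time the observer measures no curvature, and the geometry around the black hole is exactly that of Kerr. The region between them contains only gravitational waves.
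\end{remark}

\end{document}
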